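\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Si}{Si}
\DeclareMathOperator{\Cin}{Cin}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Shock-free periodic waves for Euler equations]{Shock-free periodic waves of the isentropic Euler equations in a three-dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one space dimension, every compression in an isentropic gas steepens into a singularity. We show that this fails in three dimensions, even for radially symmetric flows in a closed container. For every adiabatic exponent $\gamma>1$ and every radial acoustic mode of a ball, we construct real analytic time-periodic solutions of the isentropic Euler equations that bifurcate from this mode. They exist for a set of amplitudes of Lebesgue density one at zero. The flows are irrotational, unforced and regular at the center, and both wave families are compressive during every period. The nonresonance and nondegeneracy conditions needed in the construction are proved, not assumed.
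\end{abstract}

\maketitle

\section{Introduction}

An isentropic gas in $\R^d$, with density $\rho>0$ and velocity $\mathbf u$, obeys
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\nabla\cdot(\rho\mathbf u)=0,\\
(\rho\mathbf u)_t+\nabla\cdot(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,
\end{cases}
\qquad p=K\rho^\gamma,\quad K>0,\quad\gamma>1.
\end{equation}
We let the gas fill the unit ball and take the wall to be rigid. A radially symmetric flow has $\rho=\rho(r,t)$ and $\mathbf u=u(r,t)\mathbf x/r$, where $r=|\mathbf x|$. It satisfies
\begin{equation}\label{radial}
\begin{cases}
(r^{d-1}\rho)_t+(r^{d-1}\rho u)_r=0,\\
u_t+uu_r+p_r/\rho=0,
\end{cases}
\qquad u(0,t)=u(1,t)=0.
\end{equation}
Must a compression in such a flow end in a singularity? We prove that for $d=3$ the answer is no.

For $d=1$ the answer is yes. Lax \cite{Lax} and Chen, Pan and Zhu \cite{CPZ} showed, for data of any size, that a classical solution breaks down exactly when it contains compression initially. By reflection across the walls, every nonconstant classical solution of \eqref{radial} with $d=1$ therefore has a finite lifespan. If the oscillation is small, the resulting shocks bring the gas to rest, by the theorem of Glimm and Lax \cite{GL}.

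The known results for $d\ge2$ point in the same direction. Breakdown near a constant state was proved by Sideris \cite{Sid}, Alinhac \cite{Al93}, and Christodoulou and Miao \cite{CM}. Recently Klainerman, Wang, Yang and Yu \cite{KWYY} proved it for every sufficiently small multiple of any nontrivial, compactly supported, irrotational disturbance in $\R^3$. For large radial data, Cai, Chen and Wang \cite{CCW} extended the method of \cite{Lax,CPZ} to expanding waves, and obtained a singularity whenever the compression exceeds a threshold. Chen, El-Katri, Hu and Shen \cite{CEHS} showed that purely rarefactive expanding waves stay smooth, and suggested that weak compression need not produce a shock. The global smooth solutions in \cite{Gra,CEHS,ASY} all live in unbounded regions, where the waves spread out and weaken. In a closed container this cannot happen, since a classical solution keeps its acoustic energy.

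Time-periodic sound waves were obtained by Temple and Young \cite{TY} for the full Euler system with $d=1$. Their construction needs a nonconstant, nonresonant entropy profile, and it excludes isentropic flow. Periodic isentropic flows are also known when the period is imposed by boundary data; see for example \cite{YZ}. In acoustics, formal expansions have long indicated that oscillations in a spherical cavity can be free of shocks, because the eigenfrequencies are not multiples of one another \cite{KT,Che,KY}. Such expansions do not control the high harmonics, where small divisors appear. We are not aware of an earlier construction of a nonconstant time-periodic irrotational solution of \eqref{euler} in a fixed container.

The proof has three parts. First, we use characteristic coordinates in which the center and the wall are straight lines, and we treat the coordinates as unknowns. Up to a quadratic error, the linearized equations then split into a transport equation and a one-dimensional wave equation with a potential that is regular at the center. This step follows the ideas of Arnold's theorem on circle maps \cite{Arn}, Alinhac's good unknown \cite{Al89} and Zehnder's approximate inverses \cite{Zeh}. Changes of variables play a similar role for standing water waves \cite{PT,IPT}. As in \cite{TY}, we use time reversal symmetry and integrate in the space direction.

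Second, the problem has no free parameter, such as an entropy profile, with which resonances could be removed. We exclude exact resonances by the Hermite--Lindemann theorem. To avoid near resonances we use the mean time that a sound signal needs to cross the ball. We compute its dependence on the amplitude, and show that the leading coefficient is negative for all modes and all $\gamma>1$.

Third, we run a Newton iteration in spaces of analytic functions, in the tradition of Craig and Wayne \cite{CW}. The linearized operator is inverted by estimating products of two divisors, a device taken from Berti and Bolle \cite{BB}.

The results are stated in Section 2. Section 3 introduces the characteristic coordinates. Section 4 constructs approximate solutions and computes the crossing time. Section 5 solves the linearized problem, and Section 6 contains the iteration.

\section{Main results}

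From now on $d=3$. As in \cite{CCW}, the sound speed, the characteristic speeds and the Riemann variables are
\[
h=\sqrt{K\gamma}\,\rho^{\frac{\gamma-1}2},\qquad c_1=u-h,\quad c_2=u+h,\qquad
w=u+\frac{2h}{\gamma-1},\quad z=u-\frac{2h}{\gamma-1}.
\]

\begin{definition}
An \emph{analytic periodic solution} is a solution of \eqref{radial}, periodic in $t$, such that $\rho>0$ and $(\rho,\mathbf u)$ is real analytic in $(\mathbf x,t)$ on $\{|\mathbf x|\le1\}\times\R$.
\end{definition}

Fix a density $\bar\rho>0$, with sound speed $\bar h$, and put
\[
y(r)=\frac{\sin r}{r}.
\]
The linearization of \eqref{radial} at $(\bar\rho,0)$ has a standing wave with profile $y(kr)$ and frequency $k\bar h$ whenever $y'(k)=0$, that is,
\begin{equation}\label{root}
\tan k=k,\qquad k>0.
\end{equation}
The smallest root is $4.4934\ldots$. Each of these waves persists in the nonlinear system.

\begin{thm}\label{main}
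Let $\gamma>1$, $K>0$, $\bar\rho>0$, and let $k$ be any root of \eqref{root}. There is a Borel set $\mathcal A\subset(0,1)$ with
\[
\lim_{\ve\to0}\frac{|\mathcal A\cap(0,\ve)|}{\ve}=1
\]
such that, for every $a\in\mathcal A$, problem \eqref{radial} has an analytic periodic solution with mean density $\bar\rho$ and minimal period $2\pi/\omega$. Here $\omega=k\bar h+O(a^2)$, and
\begin{equation}\label{asym}
\begin{aligned}
\rho(r,t)&=\bar\rho-a\bar\rho\,y(kr)\cos\omega t+O(a^2),\\
u(r,t)&=a\bar h\,y'(kr)\sin\omega t+O(a^2)
\end{aligned}
\end{equation}
in every $C^m$ norm.
\end{thm}

The second theorem describes the characteristics and the compression of these solutions. We measure compression by the gradient variables of \cite{CEHS},
\[
\alpha=w_r+\frac{2hu}{rc_2},\qquad \beta=z_r-\frac{2hu}{rc_1}.
\]
The second family is compressive where $\alpha<0$, and the first where $\beta<0$. A \emph{sound signal} is a curve that runs from the wall to the center along a 1-characteristic, returns along a 2-characteristic, and repeats this forever.

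\begin{thm}\label{char}
The solutions in Theorem \ref{main} can be chosen with the following properties.

(i) There is a strictly decreasing function $\ell(a)=k+\kappa a^2+O(a^4)$, with $\kappa<0$, such that every sound signal meets the wall at times $t_n$ satisfying
\[
\omega t_n=2n\,\ell(a)+O(1)\qquad\text{as }n\to\infty.
\]
The number $\ell(a)/\pi$ is irrational for $a\in\mathcal A$. Different amplitudes give solutions that are not time translates of each other.

(ii) There is $c>0$, independent of $a$, such that at every radius $r\in(0,1]$ each of $\alpha$ and $\beta$ is below $-ca$ for at least one third of every period.
\end{thm}

Thus neither the blowup criterion of \cite{Lax,CPZ} nor the decay theorem of \cite{GL} extends to radial flows in the ball.

\begin{remark}
The solutions are small and confined, so they do not conflict with the blowup theorems for strong compression or for the whole space quoted above. We make no claim about their stability, or about amplitudes outside $\mathcal A$. The case $d=2$ is not covered; our method would need an analogue of Lemma \ref{nonres} for the zeros of the Bessel function $J_1$.
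\end{remark}

Below, $\gamma$ and $k$ are fixed, and
\[
\theta=\gamma-1,\qquad \Gamma=\frac{\gamma+1}2.
\]
The constants $C,c>0$ depend only on $\gamma$ and $k$, and $q$ is an absolute exponent. All three may change from line to line. The mean of a $2\pi$-periodic function is written $\langle\cdot\rangle$.

\section{Characteristic coordinates}

\subsection{The equations}
Suppose that $(\rho,u)$ solves the differential equations \eqref{radial} with $K=1/\gamma$. Then, for $\lambda_1,\lambda_2>0$,
\begin{equation}\label{scale}
(\lambda_1\rho,\lambda_3u)(\lambda_2r,\lambda_2\lambda_3t),\qquad \lambda_3=\sqrt{K\gamma}\,\lambda_1^{\theta/2},
\end{equation}
solves them with a general $K$. So we take $K=1/\gamma$, fix the period to be $2\pi$, and leave the radius $R_0$ of the ball and the mean density free. We look for a potential $\Phi(r,t)$, even in $r$ and odd in $t$, and set
\[
u=\Phi_r,\qquad h^2=\rho^\theta=1-\theta\big(\Phi_t+\tfrac12\Phi_r^2\big).
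\]
The momentum equation then holds automatically. With $\Delta=\partial_r^2+\frac2r\partial_r$, the mass equation and the wall condition become
\begin{equation}\label{pot}
\Delta\Phi-\Phi_{tt}=(\Phi_r^2)_t+\theta\Phi_t\Delta\Phi+\Phi_r^2\big(\Phi_{rr}+\tfrac\theta2\Delta\Phi\big),\qquad \Phi_r(R_0,t)=0.
\end{equation}

We parametrize the graph of $\Phi$ by
\[
(r,t,\Phi)=Z(s,\tau)=(R,T,\phi)(s,\tau).
\]
The rest state is $Z^0=(s,\tau,0)$. We require $Z-Z^0$ to be $2\pi$-periodic in $\tau$. We also require $R$ to be odd in $s$ and even in $\tau$, and $T,\phi$ to be even in $s$ and odd in $\tau$.

All functions are real for real arguments and holomorphic in a domain
\[
\Omega_\sigma=\{(s,\tau)\in\mathbb C^2:\ |\im s|+|\im\tau|<\sigma,\ |\re s|<k+1+\sigma\},\qquad 0<\sigma\le2.
\]
Let $\|\cdot\|_\sigma$ be the supremum norm on $\Omega_\sigma$, or on $|\im\tau|<\sigma$ for a function of $\tau$ alone. Let $|U|_\sigma$ be the largest of the norms $\|\cdot\|_\sigma$ of the derivatives of $U$ of order at most $10$. We use two facts repeatedly:
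\begin{equation}\label{cauchy}
\|\partial f\|_{\sigma-\delta}\le\delta^{-1}\|f\|_\sigma,\qquad
\frac{f(s,\tau)}s=\int_0^1f_s(xs,\tau)\,dx\quad\text{if }f(0,\cdot)=0.
\end{equation}
The second says that division by $s$ costs one derivative.

Throughout, $|Z-Z^0|_\sigma$ is small. The derivatives in $r$ and $t$ become
\[
D_r=\frac{T_\tau\partial_s-T_s\partial_\tau}J,\qquad D_t=\frac{R_s\partial_\tau-R_\tau\partial_s}J,\qquad J=R_sT_\tau-R_\tau T_s.
\]
We define $u=D_r\phi$ and $h^2=\rho^\theta=1-\theta(D_t\phi+\frac12u^2)$, and we put
\[
W=R\sqrt{\rho/h},\qquad \partial_+=\partial_\tau+\partial_s.
\]
Then $u$ is odd in each variable, $\rho$ and $h$ are even in each variable, and $J$, $h$, $R/s$, $W/s$ are close to $1$. For a real parameter $\ell$ near $k$, define $\E_\ell(Z)=(E_0,E_1,E_2,E_3)$ by
\begin{equation}\label{E}
\begin{aligned}
E_0&=D_t\rho+R^{-2}D_r(R^2\rho u),& E_1&=\partial_+R-c_2\,\partial_+T,\\
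E_2&=R(\ell,\cdot)-\langle R(\ell,\cdot)\rangle,& E_3&=(R_sWu)(\ell,\cdot).
\end{aligned}
\end{equation}
The nonzero factor $R_sW$ in $E_3$ only serves to simplify the linearization.

We call $F=(F_0,F_1,F_2,F_3)$ a \emph{datum} if it is $2\pi$-periodic in $\tau$ and has the symmetries of $\E_\ell(Z)$. That is, $F_0$ is even in $s$ and odd in $\tau$; $F_1(-s,-\tau)=F_1(s,\tau)$; $F_2$ is even with mean zero; and $F_3$ is odd. An example is
\[
\be=(0,0,0,\sin\tau).
\]
We have $\E_\ell(Z^0)=0$. By \eqref{cauchy}, $\E_\ell$ is an analytic map from the norm $|\cdot|_\sigma$ to the norm $\|\cdot\|_\sigma$. Its first and second derivatives in $Z$, and its Lipschitz constant in $\ell$, are bounded uniformly in $\sigma$.

\begin{lma}\label{back}
Let $|Z-Z^0|_1$ be small and $\E_\ell(Z)=0$. Then $R(\ell,\cdot)$ is a constant $R_0$, and $(R,T)$ is an analytic diffeomorphism of $[-\ell,\ell]\times\R$ onto $[-R_0,R_0]\times\R$. The function $\Phi=\phi\circ(R,T)^{-1}$ is even in $r$, is $2\pi$-periodic in $t$, and solves \eqref{pot}. A sound signal that leaves the wall at time $T(\ell,\tau)$ returns at time $T(\ell,\tau+2\ell)$.
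\end{lma}

\begin{proof}
The map $(R,T)$ is $C^1$-close to the identity on a convex set. Since $E_2=0$, it sends the lines $s=\pm\ell$ onto the lines $r=\pm R_0$. This gives the diffeomorphism, and $E_0=E_3=0$ gives \eqref{pot}. Since $E_1=0$, the segment from $(-\ell,\tau)$ to $(\ell,\tau+2\ell)$ is mapped to a curve with $dr/dt=c_2$. Because $c_2(-r,t)=-c_1(r,t)$, the part of this curve in $r<0$ is the mirror image of a 1-characteristic. Finally, $T(-\ell,\tau)=T(\ell,\tau)$.
\end{proof}

\subsection{The linearized system}
We split a variation of $Z$ into a change of coordinates and a change of the potential. Let $\psi$ be odd in $s$ and in $\tau$, and let $\chi(-s,-\tau)=-\chi(s,\tau)$, both periodic in $\tau$. Set
\begin{equation}\label{var}
\begin{gathered}
\varphi=\frac\psi W,\qquad \zeta(s,\tau)=\frac{\chi(s,\tau)-\chi(-s,\tau)}2,\qquad \xi=\zeta-\chi,\\
\dot Z=\zeta Z_s+\xi Z_\tau+(0,0,\varphi).
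\end{gathered}
\end{equation}
Then $\dot Z$ has the symmetries required of $Z-Z^0$. We also put
\begin{gather*}
V=\frac{W_{ss}-W_{\tau\tau}}W,\qquad b=\frac{W_s}W(\ell,\cdot),\qquad g=R_s-c_2T_s,\\
\mathcal D=D_t+uD_r,\qquad \mathcal C=D_r-\frac\theta{2h}\mathcal D.
\end{gather*}
Since $W$ is odd in $s$, the function $V$ is holomorphic at $s=0$. It is even in each variable. For a datum $F$, consider the following system for $\psi$, $\chi$ and two real numbers $\dot R_0$, $\mu$:
\begin{align}
\psi_{ss}-\psi_{\tau\tau}-V\psi&=JR^2W^{-1}F_0,\label{La}\\
\psi_s-b\psi+Wu_s\,(F_2+\dot R_0)&=F_3+\mu\sin\tau&&\text{at }s=\ell,\label{Lb}\\
g\,\partial_+\chi&=F_1+(\partial_+T)\,\mathcal C\varphi,\label{Lc}\\
R_s\zeta&=F_2+\dot R_0&&\text{at }s=\ell.\label{Ld}
\end{align}

\begin{lma}\label{lin}
If \eqref{La}--\eqref{Ld} hold, then $\E_\ell'(Z)\dot Z=F+\mu\be+\mathcal Q$, where
\[
\|\mathcal Q\|_{\sigma-\delta}\le C\delta^{-q}\|\E_\ell(Z)\|_\sigma\big(\|\psi\|_\sigma+\|\chi\|_\sigma\big),\qquad 0<\delta<\sigma.
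\]
\end{lma}

\begin{proof}
We write $\equiv$ for equality up to terms that contain a component of $\E_\ell(Z)$, or a derivative of one, as a factor. Let $X=\zeta\partial_s+\xi\partial_\tau$. The quantities $u$, $c_2$ and $E_0$ do not depend on how the graph is parametrized. By the chain rule, their variations are therefore
\[
\dot u=Xu+D_r\varphi,\qquad \dot c_2=Xc_2+\mathcal C\varphi,\qquad \dot E_0=XE_0+\mathcal L\varphi.
\]
Here $R^2\mathcal L\varphi$ is the divergence, with respect to $dr\,dt=J\,ds\,d\tau$, of the vector field
\begin{equation}\label{field}
R^2\rho h^{-2}\big[(hD_r\varphi)\,hD_r-(\mathcal D\varphi)\,\mathcal D\big].
\end{equation}
The parts of $E_1$ that are even and odd in $s$ give
\begin{equation}\label{conf}
R_s\equiv uT_s+hT_\tau,\qquad R_\tau\equiv uT_\tau+hT_s.
\end{equation}
Hence
\[
\partial_s\equiv T_s\mathcal D+T_\tau hD_r,\qquad \partial_\tau\equiv T_\tau\mathcal D+T_shD_r,\qquad J\equiv h(T_\tau^2-T_s^2).
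\]
So the field \eqref{field} is $\equiv J^{-1}W^2(\varphi_s\partial_s-\varphi_\tau\partial_\tau)$, and
\[
\dot E_0\equiv\frac{(W^2\varphi_s)_s-(W^2\varphi_\tau)_\tau}{JR^2}=\frac W{JR^2}(\psi_{ss}-\psi_{\tau\tau}-V\psi)=F_0.
\]
Next, $R_\tau-c_2T_\tau=E_1-g$, so that
\[
\dot E_1=XE_1+g\,\partial_+\zeta+(E_1-g)\,\partial_+\xi-(\partial_+T)\,\mathcal C\varphi\equiv F_1.
\]
At $s=\ell$ we have $R_\tau\equiv0$, $u\equiv0$ and $u_\tau\equiv0$. By \eqref{conf}, $T_s\equiv0$ there as well, and thus $R_sD_r\varphi\equiv\varphi_s$. It follows that $\dot E_2\equiv R_s\zeta-\langle R_s\zeta\rangle=F_2$ and
\[
\dot E_3\equiv W\varphi_s+Wu_sR_s\zeta=F_3+\mu\sin\tau.
\]
The neglected terms are bilinear in $\E_\ell(Z)$ and $(\xi,\zeta,\varphi)$, and involve finitely many derivatives. Their coefficients are bounded, except for a factor $1/s$ in $\dot E_0$. Their sum $\mathcal Q$ is holomorphic, so \eqref{cauchy} gives the estimate.
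\end{proof}

\subsection{Solution formulas}\label{formulas}
We integrate \eqref{La} outward from the center. With straight paths of integration, let
\[
\K f(s,\tau)=\frac12\int_0^s\int_{s'-s}^{s-s'}f(s',\tau+x)\,dx\,ds'.
\]
The paths stay in $\Omega_\sigma$, so $\|\K f\|_\sigma\le C\|f\|_\sigma$. The operator $\K$ preserves parity in each variable, and $(\partial_s^2-\partial_\tau^2)\K f=f$. As $V$ is small, \eqref{La} has the solutions
\begin{equation}\label{wave}
\psi=(I-\K V)^{-1}\Big(\K(JR^2W^{-1}F_0)+\sum_{j\ge1}f_j\sin js\,\sin j\tau\Big).
\end{equation}
At $Z=Z^0$ we have $W=s$, $V=0$ and $b=1/\ell$. The $j$-th term of the sum then contributes $f_jd_j(\ell)\sin j\tau$ to the left side of \eqref{Lb}, where
\begin{equation}\label{dj}
d_j(\ell)=j\cos j\ell-\frac{\sin j\ell}\ell.
\end{equation}

Equations \eqref{Lc} and \eqref{Ld} have the form $\partial_+\chi=H$, $\zeta(\ell,\cdot)=v$, where $H(-s,-\tau)=H(s,\tau)$ and $v$ is even. We take
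\begin{equation}\label{transport}
\chi=\int_0^sH(s',\tau-s+s')\,ds'+\sum_{j\ge1}\chi_j\sin j(\tau-s).
\end{equation}
The $j$-th term of the sum contributes $-\chi_j\sin j\ell\,\cos j\tau$ to $\zeta(\ell,\cdot)$. So the $\chi_j$ are found by dividing by $\sin j\ell$, provided that the means agree:
\begin{equation}\label{mean}
\langle v\rangle=\frac12\int_{-\ell}^\ell\langle H(s,\cdot)\rangle\,ds.
\end{equation}

\section{Approximate solutions and the crossing time}

\subsection{Expansion in the amplitude}

\begin{lma}\label{nonres}
We have $\sin jk\ne0$ for all $j\ge1$, and $d_j(k)\ne0$ for all $j\ge2$.
\end{lma}

\begin{proof}
By \eqref{root}, $e^{2\ii k}=(1+\ii k)/(1-\ii k)$. The Hermite--Lindemann theorem \cite{Bak} says that the exponential of a nonzero algebraic number is transcendental. Hence $k$ is transcendental. If $\sin jk=0$ or $d_j(k)=0$, then $k$ is a root of
\[
(1+\ii x)^j-(1-\ii x)^j\qquad\text{or}\qquad (1+\ii x)^j(1-\ii jx)-(1-\ii x)^j(1+\ii jx),
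\]
respectively. At $x=\ii$ these polynomials equal $-2^j$ and $2^j(j-1)$. So they are nonzero polynomials with algebraic coefficients, which is a contradiction.
\end{proof}

A function has \emph{type $m$} if it is entire in $s$ and contains only the harmonics $e^{\ii j\tau}$ with $|j|\le m$ and $j-m$ even.

\begin{lma}\label{series}
For $\ell$ near $k$ there are polynomials
\[
Z(a,\ell)=Z^0+\sum_{m=1}^{24}a^mZ_m,\qquad \mu(a,\ell)=\sum_{m=1}^{24}a^m\mu_m,
\]
with coefficients analytic in $\ell$, such that
\begin{equation}\label{app}
\E_\ell(Z(a,\ell))=\mu(a,\ell)\,\be+O(a^{25})
\end{equation}
in $\|\cdot\|_2$. The remainder is analytic in $a$. The coefficient $Z_m$ has type $m$, and $\mu_m=0$ for even $m$. Moreover $\mu_1=d_1(\ell)$, and the last component of $Z_1$ is $y(s)\sin\tau$.
\end{lma}

\begin{proof}
At $Z=Z^0$, Lemma \ref{lin} holds with $\mathcal Q=0$, and $\dot R_0$ drops out of \eqref{Lb}. For $m=1$ take $F=0$, $\psi=\sin s\sin\tau$ and $\mu_1=d_1(\ell)$. For $m\ge2$, let $-F$ be the coefficient of $a^m$ in $\E_\ell(Z^0+\dots+a^{m-1}Z_{m-1})$. It has type $m$, because types add under multiplication. In \eqref{wave} take $f_1=0$, and choose $f_2,\dots,f_m$ and $\mu=\mu_m$ so that \eqref{Lb} holds. In both cases, choose $\dot R_0$ from \eqref{mean} and $\chi$ from \eqref{transport}, and put $Z_m=\dot Z$. These steps preserve the type. They use finitely many divisors, none of which vanishes near $k$, by Lemma \ref{nonres}.
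\end{proof}

The quotient $\mu(a,\ell)/a$ is analytic in $(a^2,\ell)$ and equals $d_1(\ell)$ at $a=0$. We have $d_1(k)=0$ and $d_1'(k)=-\sin k\ne0$. So the quotient vanishes on an analytic curve $\ell=\ell(a)$, and for some constant $\kappa$,
\begin{equation}\label{curve}
\ell(a)=k+\kappa a^2+O(a^4),\qquad (\partial_a\mu)(a,\ell(a))=2\kappa a^2\sin k+O(a^4).
\end{equation}
The rest of this section proves that $\kappa<0$.

\subsection{A formula for $\kappa$}
Let $\Si(x)=\int_0^xy\,dr$ be the sine integral. Put $\lambda=1+k^{-2}=1/\sin^2k$ and
\begin{gather*}
A=\int_0^ky^2\,dr,\qquad P=\int_0^kr^2y^4\,dr,\qquad S(r)=\tfrac12\Si(2r)-\tfrac14\Si(4r),\\
M=4\int_0^kS(r)\,\frac{\sin^2r\cos2r}r\,dr,\qquad N=\int_0^k\Si(2r)\,\frac{\sin^2r}r\,dr.
\end{gather*}

\begin{lma}\label{formula}
We have
\begin{equation}\label{kappa}
2\kappa=\Gamma^2\kappa_0-\frac\gamma{12}\Big(5A-7\lambda P+\frac1{\lambda k}\Big)+\frac1{20}\Big(5A-7\lambda P-\frac2{\lambda k}\Big),
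\end{equation}
where
\begin{equation}\label{kappa0}
\kappa_0=\lambda\big(\tfrac32A-2P-M-N\big)+\frac{N-\frac32A}{k^2}
+\frac{\lambda(3+k^{-2})S(k)^2-\frac14\Si(2k)^2}k.
\end{equation}
\end{lma}

\begin{proof}
The function $Z(a,\ell(a))$ solves $\E_{\ell(a)}=0$ up to $O(a^{25})$. So the conclusions of Lemma \ref{back} hold for it up to this order, with $R_0=\langle R(\ell,\cdot)\rangle$. Types are preserved when we pass to the variables $(r,t)$. Hence $R_0=k+R_2a^2+O(a^4)$ and
\[
\Phi=a\,y\sin t+a^2y_2\sin2t+a^3(y_3\sin t+\tilde y_3\sin3t)+O(a^4),
\]
with profiles that are even and analytic in $r$. We compute first $R_2$, and then $\kappa-R_2$.

Write $[f]=\int_0^kr^2f\,dr$, $B=\int_0^k(y')^2dr$ and $Q=[(y')^4]$. Recall that $\Delta y=-y$ and $y'(k)=0$. Integrating the derivatives of $r^2y^3y'$, $r^2y(y')^3$, $r(y^2+(y')^2)$ and $r^3(y^2+(y')^2)^2$ over $[0,k]$ gives
\begin{equation}\label{ids}
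\begin{gathered}
{[y^2(y')^2]}=\frac P3,\qquad [y(y')^2y'']=\frac P6-\frac Q2,\\
3B=A-\frac1{\lambda k},\qquad 5Q=\frac73P-\frac1{\lambda^2k}.
\end{gathered}
\end{equation}

\emph{Step 1: the radius.} The terms of order $a^2$ and $a^3$ in \eqref{pot} give
\begin{gather*}
\Delta y_2+4y_2=(y')^2-\tfrac\theta2y^2,\\
\Delta y_3+y_3=-y'y_2'+\theta\big(\tfrac12y\Delta y_2+yy_2\big)+\tfrac34(y')^2\big(y''-\tfrac\theta2y\big),
\end{gather*}
with $y_2'(k)=0$ and $y_3'(k)=R_2\,y(k)$. Write $y_2=\frac12y^2-\Gamma v/r$. Then
\[
v''+4v=\frac{\sin^2r}r,\qquad v(0)=0,\qquad kv'(k)=v(k).
\]
Since $S'=\sin^2r\,\sin2r/r$, the solution is $v=\frac12(\tilde S\sin2r-S\cos2r)$, where $\tilde S'=\sin^2r\,\cos2r/r$. By \eqref{root},
\begin{equation}\label{trig}
\sin2k=\frac{2k}{1+k^2},\qquad \cos2k=\frac{1-k^2}{1+k^2}.
\end{equation}
So the boundary condition reads $2k\tilde S(k)=(3+k^{-2})S(k)$. For $I_0=[y^2v/r]$ we obtain
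\[
4I_0=2\int_0^k(\tilde SS'-S\tilde S')\,dr=\frac{(3+k^{-2})S(k)^2}k-M.
\]
Now multiply the equation for $y_3$ by $r^2y$ and integrate. The left side gives $k^2y(k)y_3'(k)=R_2/\lambda$. On the right side we use \eqref{ids} and
\[
-[yy'y_2']=\tfrac12[y^2\Delta y_2],\qquad [y^2\Delta y_2]=-4[y^2y_2]+\big(\tfrac13-\tfrac\theta2\big)P,
\]
together with $[y^2y_2]=\frac12P-\Gamma I_0$. The result is
\begin{equation}\label{R2}
R_2=\lambda\Big(\Gamma^2(2I_0-P)+\tfrac7{24}\gamma P-\tfrac38Q\Big).
\end{equation}

\emph{Step 2: the crossing time.} Expand $c_2=1+ac^{(1)}+a^2c^{(2)}+O(a^3)$. With means taken in $t$,
\[
c^{(1)}=y'\sin t-\tfrac\theta2y\cos t,\qquad \langle c^{(2)}\rangle=-\tfrac\theta8(y')^2-\tfrac{\theta^2}{16}y^2.
\]
Put $Y=e^{\ii r}y$, $f=-\ii Y'-\Gamma Y$ and $G(r)=\int_{-k}^rf$. Then $c^{(1)}=\re(e^{\ii(t-r)}f)$, and the number $G(k)=2y(k)\sin k-\Gamma\Si(2k)$ is real. Along a curve $dr/dt=c_2$, the quantity $x=t-r$ satisfies
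\[
\frac{dx}{dr}=-a\re(e^{\ii x}f)+a^2\big((c^{(1)})^2-c^{(2)}\big)+O(a^3).
\]
Two Picard iterations show that the curve leaving $r=-R_0$ at time $t$ reaches $r=R_0$ at time
\begin{equation}\label{map}
t^+=t+2R_0-aG(k)\cos(t+k)+a^2G_2(t)+O(a^3),
\end{equation}
where $G_2$ is periodic and
\[
\langle G_2\rangle=\big(1+\tfrac\theta4\big)B+\tfrac38\theta^2A-\tfrac12\im\int_{-k}^kf\,\overline G\,dr.
\]
We have $\im(Y'\overline Y)=|Y|^2=y^2$. The primitive $\int_{-k}^rY$ has real part $\frac12(\Si(2r)+\Si(2k))$, and its imaginary part vanishes at $r=\pm k$. Integration by parts therefore gives
\[
\im\int_{-k}^kf\,\overline G\,dr=2A-y(k)^2\sin2k+\Gamma\big(2y(k)\cos k\,\Si(2k)-4A\big)+2\Gamma^2N.
\]
In \eqref{map} take $t=T(\ell,\tau)$ and $t^+=T(\ell,\tau+2\ell)$. The terms of order $a$ give
\[
T(\ell,\tau)=\tau-a\frac{G(k)}{2\sin k}\sin\tau+O(a^2).
\]
The mean of $t^+-t$ in $\tau$ is $2\ell$. So the terms of order $a^2$ give
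\begin{align*}
2\kappa-2R_2&=\langle G_2\rangle-\tfrac14G(k)^2\cot k\\
&=\big(1+\tfrac\theta4\big)B+\big(\tfrac38\theta^2+\gamma\big)A-\Gamma^2\Big(N+\frac{\Si(2k)^2}{4k}\Big).
\end{align*}
Note that $\frac38\theta^2+\gamma=\frac32\Gamma^2-\frac\gamma2$. Inserting \eqref{R2}, and eliminating $B$ and $Q$ by \eqref{ids}, we obtain \eqref{kappa}.
\end{proof}

\subsection{The sign of $\kappa$}

\begin{lma}\label{sign}
For every root $k$ of \eqref{root} and every $\gamma>1$, we have $\kappa<0$.
\end{lma}

\begin{proof}
Since $k>4.49$, we have $k^2>20$, $1<\lambda<1.05$ and $\log k>1.5$. Turning the path of integration to $x+\ii[0,\infty)$ shows that
\begin{equation}\label{osc}
\Big|\int_x^\infty\frac{e^{\ii mr}}{r^n}\,dr\Big|\le\frac1{mx^n}\qquad(x,m>0,\ n\ge1).
\end{equation}
The integrals defining $A$ and $P$, taken over $(0,\infty)$, equal $\pi/2$ and $\pi/4$. Hence $P<\pi/4$, and \eqref{osc} gives
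\begin{equation}\label{AP}
\begin{gathered}
A\ge\frac\pi2-\frac1{2k}-\frac1{4k^2}>1.44,\\
\tfrac32A-2P=\frac\pi4+\int_k^\infty\frac{\cos4r-\cos2r}{4r^2}\,dr\le\frac\pi4+\frac6{32k^2}.
\end{gathered}
\end{equation}
In particular $5A-7\lambda P>0$. So the last two terms in \eqref{kappa} have a negative sum, and it remains to show that $\kappa_0<0$.

Put $\varsigma(x)=\frac\pi2-\Si(x)$ and $\Cin(x)=\int_0^x(1-\cos r)\,dr/r$. Recall that $\Cin(x)=\gamma_E+\log x+\int_x^\infty\cos r\,dr/r$, where $\gamma_E=0.5772\ldots$ is Euler's constant. By \eqref{osc} and one integration by parts,
\begin{equation}\label{si}
|\varsigma(x)|\le\frac1x,\quad \Big|\varsigma(x)-\frac{\cos x}x\Big|\le\frac1{x^2},\quad
\Big|\Cin(x)-\gamma_E-\log x+\frac{\sin x}x\Big|\le\frac1{x^2}.
\end{equation}
By \eqref{trig}, $x\sin x$ is greater than $1$ at $x=2k$ and less than $-1$ at $x=4k$. Therefore
\begin{equation}\label{cin}
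\Cin(2k)\le\gamma_E+\log2k,\qquad \Cin(4k)\ge\gamma_E+\log4k.
\end{equation}

The last term of \eqref{kappa0} is negative. Indeed, $\lambda(3+k^{-2})<1.8^2$, while \eqref{si} gives $S(k)>0$ and
\[
1.8\,S(k)-\tfrac12\Si(2k)=0.4\Si(2k)-0.45\Si(4k)\le0.4\cdot1.69-0.45\cdot1.51<0.
\]

To estimate $M$ and $N$, put
\[
\varsigma_m(r)=\varsigma(mr)=\int_m^\infty\frac{\sin xr}x\,dx,\qquad v_n(r)=\frac{1-\cos nr}r=\int_0^n\sin xr\,dx.
\]
By Parseval's identity for the sine transform,
\begin{equation}\label{pars}
\int_0^\infty\varsigma_mv_n\,dr=\frac\pi2\max\Big\{\log\frac nm,\,0\Big\}.
\end{equation}
In this notation,
\[
M=\int_0^k\big(\tfrac\pi8-\tfrac12\varsigma_2+\tfrac14\varsigma_4\big)(v_4-2v_2)\,dr,\qquad
N=\int_0^k\big(\tfrac\pi4-\tfrac12\varsigma_2\big)v_2\,dr.
\]
With $\Theta=\frac12\varsigma_2(v_2-v_4)+\frac14\varsigma_4(v_4-2v_2)$, identity \eqref{pars} yields
\[
M+N=\frac\pi8\Cin(4k)-\frac\pi4\log2-\int_k^\infty\Theta\,dr.
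\]
The second bound in \eqref{si} shows that
\[
\Theta\le\frac{-5+6\cos2r-6\cos4r+6\cos6r-\cos8r}{32r^2}+\frac5{16r^3}.
\]
So $\int_k^\infty\Theta\,dr\le-\frac5{32k}+\frac{11}{32k^2}$, by \eqref{osc}. Since $5k>17$, this and \eqref{AP}, \eqref{cin} give
\[
\tfrac32A-2P-M-N\le\frac\pi8(2-\gamma_E-\log k)\le\frac\pi8(1.43-\log k)<0.
\]
In the same way,
\[
N=\frac\pi4\Cin(2k)+\frac12\int_k^\infty\varsigma_2v_2\,dr\le\frac\pi4(\gamma_E+\log2k)+\frac1{2k},
\]
so that $N-\frac32A\le\frac\pi4(\log k-1.3)$. Altogether,
\[
\kappa_0\le\frac\pi8(1.43-\log k)+\frac\pi{80}(\log k-1.3)=\frac\pi8(1.3-0.9\log k)<0.\qedhere
\]
\end{proof}

\section{The linearized problem}

Let $\ve>0$ be small and
\[
\Lambda=\{\ell(a):\ve\le a\le2\ve\}.
\]
By Lemma \ref{sign}, $\Lambda$ is an interval of length comparable to $\ve^2$, and the inverse function $a(\ell)$ has Lipschitz constant $C/\ve$ on it. For $\ell\in\Lambda$ put $Z^*_\ell=Z(a(\ell),\ell)$. Then
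\begin{equation}\label{start}
\|\E_\ell(Z_\ell^*)\|_2\le\ve^{24},\qquad |Z^*_\ell-Z^*_{\ell'}|_2\le C\ve^{-1}|\ell-\ell'|.
\end{equation}
In this section we assume that
\begin{equation}\label{near}
\ell\in\Lambda,\qquad 1\le\sigma\le2,\qquad |Z-Z^*_\ell|_\sigma\le\ve^5.
\end{equation}

\subsection{The small divisors}
For $j\ge2$ let
\[
\psi_j=(I-\K V)^{-1}(\sin js\,\sin j\tau).
\]
Then $\|\psi_j\|_{\sigma'}\le2e^{j\sigma'}$ for $0<\sigma'\le\sigma$. Let $\B_{mj}$ be the coefficient of $\sin m\tau$ in $(\partial_s\psi_j-b\psi_j)(\ell,\cdot)$. We denote the diagonal entries by
\[
\tilde d_j=\tilde d_j(\ell,Z)=\B_{jj}.
\]

\begin{lma}\label{matrix}
Let $m,j\ge2$ and $n=|m-j|$. Then $|\tilde d_j-d_j(\ell)|\le C\ve^2$, and
\begin{equation}\label{entries}
|\B_{mj}|\le C\ve\quad\text{if }n=1,\qquad |\B_{mj}|\le C\ve^2n^{-4}e^{-\sigma n}\quad\text{if }n\ge2.
\end{equation}
Moreover, $\tilde d_j-d_j$ changes by at most $Cj|\ell-\ell'|+C|Z-Z'|_1$ when $(\ell,Z)$ is replaced by another pair $(\ell',Z')$ satisfying \eqref{near}.
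\end{lma}

\begin{proof}
For $f=\sum f_ne^{\ii n\tau}$ put $\|f\|_*=\sum(1+|n|)^4e^{\sigma|n|}|f_n|$. This is an algebra norm, bounded by $C(\|f\|_\sigma+\|\partial_\tau^6f\|_\sigma)$. Say that $f$ is \emph{almost monochromatic} if it is the sum of a term of size $O(\ve)$ containing only the harmonics $\pm1$, and a term of size $O(\ve^2)$ in $\|\cdot\|_*$.

The potential $V$ involves three derivatives of $Z$ and one division by $s$. Also $Z=Z^0+aZ_1+O(\ve^2)$ in $|\cdot|_\sigma$, and $Z_1$ has type $1$. Hence
\begin{equation}\label{mono}
V(s,\cdot),\qquad b-\frac1\ell,\qquad (Wu_s)(\ell,\cdot)
\end{equation}
are almost monochromatic, uniformly for $0\le s\le k+1$.

Write $(I-\K V)^{-1}(e^{\ii j\tau}\sin js)=e^{\ii j\tau}(\sin js+v)$. The Fourier coefficients of $v$ satisfy
\begin{equation}\label{volt}
v_n(s)=\int_0^s\frac{\sin((j+n)(s-s'))}{j+n}\,\big(V(\sin js'+v)\big)_n(s')\,ds',
\end{equation}
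where the kernel is $s-s'$ if $j+n=0$. For real $s$, the kernel and its $s$-derivative are bounded uniformly in $j$ and $n$. Iterating \eqref{volt} shows that $v$ and $v_s$ are almost monochromatic, uniformly in $j$. The same then holds for
\[
f=(v_s-bv)(\ell,\cdot)-\Big(b-\frac1\ell\Big)\sin j\ell.
\]
Since $V$ and $b$ are even in $\tau$, taking odd parts gives
\[
\B_{mj}-d_j\delta_{mj}=f_{m-j}-f_{-m-j}.
\]
This proves the first three bounds.

Equation \eqref{volt} also shows that $f$ is Lipschitz in $Z$, uniformly in $j$, as long as $|Z-Z^0|_1$ is small. Finally, $\tilde d_j-d_j=f_0-f_{-2j}$. For $n=0$ and $n=-2j$ we have $|j+n|=j$, so \eqref{volt} gives $|v_n''|\le Cj$. Hence $f_0$ and $f_{-2j}$ have Lipschitz constant $Cj$ in $\ell$.
\end{proof}

Let $L\ge1$ be a large constant, to be fixed in Lemma \ref{solve}. Until then $C$ and $c$ do not depend on $L$, and $\ve$ is small depending on $L$. Put
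\[
\vartheta_j=L\ve^2(1+\ve^4j)^{-1/4}.
\]

\begin{definition}
A pair $(\ell,Z)$ satisfying \eqref{near} is \emph{nonresonant} if
\begin{align}
|\sin n\ell|&\ge\ve^3n^{-2}&&\text{for all }n\ge1,\label{D1}\\
|\tilde d_j(\ell,Z)|&\ge\vartheta_j&&\text{for all }j\ge2.\label{D2}
\end{align}
\end{definition}

The divisors allowed by \eqref{D2} are much smaller than the largest entries in \eqref{entries}. The matrix can still be inverted, because two divisors with neighboring indices are never both small.

\begin{lma}\label{invert}
Let $(\ell,Z)$ be nonresonant, with $L$ large, and let $G=\sum_{m\ge2}G_m\sin m\tau$. There is a series $\psi=\sum_{j\ge2}f_j\psi_j$, linear in $G$, such that $(\psi_s-b\psi)(\ell,\cdot)-G$ is a multiple of $\sin\tau$, and
\[
\|\psi\|_{\sigma'-\delta}\le\frac C{L\ve^2\delta^2}\|G\|_{\sigma'}\qquad\text{for }0<\delta<\sigma'\le\sigma.
\]
\end{lma}

\begin{proof}
Let $j\ge2$ and $m=j+n$ with $n\ge1$. We claim that
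\begin{equation}\label{prod}
|\tilde d_j\tilde d_m|\ge cL\ve^2\quad\text{if }n=1,\qquad |\tilde d_j\tilde d_m|\ge cL^2\ve^4n^{-2}\quad\text{if }n\ge2.
\end{equation}
Both factors are at least $\vartheta_m$ in absolute value. By \eqref{dj} and Lemma \ref{matrix},
\begin{equation}\label{lower}
|\tilde d_j|\ge j|\cos j\ell|-1.
\end{equation}
Since $|\sin n\ell|\le|\cos j\ell|+|\cos m\ell|$, it follows that
\begin{equation}\label{larger}
\max\{|\tilde d_j|,|\tilde d_m|\}\ge\tfrac j2|\sin n\ell|-1.
\end{equation}
Suppose first that $n=1$. We have $|\sin\ell|\ge0.9$, so the maximum in \eqref{larger} is at least $cm$ when $j\ge5$. For $j\le4$ this follows from Lemma \ref{nonres}. As $m\vartheta_m\ge cL\ve^2$, the first bound in \eqref{prod} holds.

Now let $n\ge2$ and $x=\ve^4m$. If $x\le n^4$, then $\vartheta_m^2\ge\frac12L^2\ve^4n^{-2}$. If $x>n^4$, then $j\ge m/2$. By \eqref{D1}, the maximum in \eqref{larger} is then at least
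\[
\frac x{4\ve n^2}-1\ge\sqrt x,
\]
and $\sqrt x\,\vartheta_m\ge\frac12L\ve^2\ge L^2\ve^4$. This proves \eqref{prod}.

Let $D=\operatorname{diag}(\tilde d_j)_{j\ge2}$, and write
\[
(\B_{mj})_{m,j\ge2}=|D|^{1/2}(\operatorname{sgn}D+\mathcal R)|D|^{1/2}.
\]
The matrix $\mathcal R$ has zero diagonal. By \eqref{entries} and \eqref{prod}, for $L$ large,
\[
\sup_j\sum_m|\mathcal R_{mj}|e^{\sigma|m-j|}\le\frac C{\sqrt L}+\frac CL\sum_{n\ge2}n^{-3}\le\frac12.
\]
So $\operatorname{sgn}D+\mathcal R$ is inverted by a Neumann series. The inverse has norm at most $2$ on sequences that are summable with the weight $e^{j(\sigma'-\delta/2)}$. Set
\[
(f_j)=|D|^{-1/2}(\operatorname{sgn}D+\mathcal R)^{-1}|D|^{-1/2}(G_m).
\]
We have $|\tilde d_j|\ge\frac12L\ve^2j^{-1/4}$ and $|G_m|\le2e^{-m\sigma'}\|G\|_{\sigma'}$. Hence
\[
\sum_j|f_j|e^{j(\sigma'-\delta)}\le\frac C{L\ve^2\delta^2}\|G\|_{\sigma'},
\]
and the lemma follows from the bound on $\psi_j$.
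\end{proof}

\subsection{The Newton step}

\begin{lma}\label{solve}
Let $(\ell,Z)$ be nonresonant, with $L$ large. For every datum $F$, system \eqref{La}--\eqref{Ld} has a solution such that, for all $0<\delta\le\frac12$,
\[
\|\psi\|_{\sigma-\delta}+\|\chi\|_{\sigma-\delta}\le C\ve^{-5}\delta^{-q}\|F\|_\sigma,\qquad |\mu|\le C\ve^{-2}\|F\|_\sigma.
\]
\end{lma}

\begin{proof}
By \eqref{wave} and Lemma \ref{invert}, for each $\dot R_0$ we can solve \eqref{La}--\eqref{Lb} with
\[
\psi=\psi^F+\dot R_0\,\psi^\circ,\qquad \|\psi^F\|_{\sigma-\delta}\le C\ve^{-2}\delta^{-q}\|F\|_\sigma.
\]
The number $\mu$ is determined by the first harmonic of \eqref{Lb}. The function $\psi^\circ$ comes from Lemma \ref{invert}, applied to $-(Wu_s)(\ell,\cdot)$ with its first harmonic removed. By \eqref{mono}, what remains is $O(\ve^2)$. So $\|\psi^\circ\|_{\sigma-\delta}\le CL^{-1}\delta^{-2}$.

The solvability condition \eqref{mean} for \eqref{Lc}--\eqref{Ld} is
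\[
\Big\langle\frac{F_2+\dot R_0}{R_s(\ell,\cdot)}\Big\rangle=\frac12\int_{-\ell}^\ell\Big\langle\frac{F_1+(\partial_+T)\,\mathcal C(\psi/W)}g\Big\rangle\,ds.
\]
This is a linear equation for $\dot R_0$ with coefficient $1+O(\ve)+O(1/L)$. We fix $L$ so large that Lemma \ref{invert} applies and this coefficient exceeds $\frac12$. Then $|\dot R_0|\le C\ve^{-2}\|F\|_\sigma$, and so $\|\psi\|_{\sigma-\delta}\le C\ve^{-2}\delta^{-q}\|F\|_\sigma$. Taking $\delta=\frac12$ gives the bound on $\mu$. Finally we define $\chi$ by \eqref{transport}. By \eqref{D1}, this costs a factor $C\ve^{-3}\delta^{-q}$.
\end{proof}

The term $\mu\be$ can be removed by varying the amplitude. Here we use $\kappa\ne0$ a second time.

\begin{lma}\label{newton}
Let $(\ell,Z)$ be nonresonant and $\|\E_\ell(Z)\|_\sigma\le\eta$. There is a variation $\dot Z$ such that, for all $0<\delta\le\frac12$,
\[
|\dot Z|_{\sigma-\delta}\le C\ve^{-5}\delta^{-q}\eta,\qquad
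\|\E_\ell(Z)+\E_\ell'(Z)\dot Z\|_{\sigma-\delta}\le C\ve^{-5}\delta^{-q}\eta^2.
\]
\end{lma}

\begin{proof}
Let $\hat Z$ and $\hat\mu$ be the partial derivatives $\partial_aZ$ and $\partial_a\mu$ of the polynomials in Lemma \ref{series}, evaluated at $(a(\ell),\ell)$. By \eqref{curve}, $|\hat\mu|\ge c\ve^2$. Differentiating \eqref{app} in $a$ and using \eqref{near}, we find
\[
\E_\ell'(Z)\hat Z=\hat\mu\,\be+F^{(2)},\qquad \|F^{(2)}\|_\sigma\le C\ve^5.
\]
Apply Lemmas \ref{solve} and \ref{lin} to $F^{(1)}=-\E_\ell(Z)$ and to $F^{(2)}$. For $i=1,2$ we obtain
\[
\E_\ell'(Z)\dot Z^{(i)}=F^{(i)}+\mu^{(i)}\be+\mathcal Q^{(i)},
\]
with $|\mu^{(1)}|\le C\ve^{-2}\eta$, $|\mu^{(2)}|\le C\ve^3$, and
\[
|\dot Z^{(i)}|_{\sigma-\delta}\le C\ve^{-5}\delta^{-q}\|F^{(i)}\|_\sigma,\qquad
\|\mathcal Q^{(i)}\|_{\sigma-\delta}\le C\ve^{-5}\delta^{-q}\eta\,\|F^{(i)}\|_\sigma.
\]
Put $x=\mu^{(1)}/(\hat\mu-\mu^{(2)})$, so that $|x|\le C\ve^{-4}\eta$, and let
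\[
\dot Z=\dot Z^{(1)}-x\,(\hat Z-\dot Z^{(2)}).
\]
Then $\E_\ell(Z)+\E_\ell'(Z)\dot Z=\mathcal Q^{(1)}+x\mathcal Q^{(2)}$, and both estimates follow.
\end{proof}

\section{Existence of periodic solutions}

\subsection{The iteration}
Condition \eqref{D2} depends on $Z$, so some values of $\ell$ must be discarded at each step. To measure them easily, we make the corrections piecewise constant in $\ell$. Put
\[
\eta_\nu=\ve^{24(3/2)^\nu},\qquad \sigma_\nu=1+2^{-\nu}\qquad(\nu\ge0).
\]
Let $\mathcal P_0=\{\Lambda\}$. For $\nu\ge1$ let $\mathcal P_\nu$ be the partition of $\Lambda$ into equal intervals whose number is the power of two in $[\eta_\nu^{-1},2\eta_\nu^{-1})$. These partitions are nested. Let $\Lambda_{-1}$ be the set of $\ell\in\Lambda$ that satisfy \eqref{D1}.

We construct sets $\Lambda_{-1}\supset\Lambda_0\supset\Lambda_1\supset\cdots$ and corrections $U_\nu(\ell)$, defined for $\ell\in\Lambda_{\nu-1}$. The correction $U_\nu$ is constant on $I\cap\Lambda_{\nu-1}$ for each $I\in\mathcal P_\nu$, and it satisfies
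\begin{equation}\label{ind}
\|\E_\ell(Z^*_\ell+U_\nu(\ell))\|_{\sigma_\nu}\le\eta_\nu,\qquad
|U_\nu(\ell)-U_{\nu-1}(\ell)|_{\sigma_\nu}\le\eta_{\nu-1}^{3/4}\quad(\nu\ge1).
\end{equation}
We start from $U_0=0$, for which the first bound is \eqref{start}. Since $\sum\eta_\nu^{3/4}\le2\ve^{18}$, assumption \eqref{near} holds at every step.

Given $U_\nu$, define
\begin{equation}\label{good}
\Lambda_\nu=\big\{\ell\in\Lambda_{\nu-1}:\ |\tilde d_j(\ell,Z^*_\ell+U_\nu(\ell))|\ge(1+2^{-\nu})\vartheta_j\ \text{ for all }j\ge2\big\}.
\end{equation}
In each $I\in\mathcal P_{\nu+1}$ that meets $\Lambda_\nu$, choose a point $\ell_I\in I\cap\Lambda_\nu$. Apply Lemma \ref{newton} at this point, with $\sigma=\sigma_\nu$ and $\delta=2^{-\nu-1}$, and set $U_{\nu+1}=U_\nu+\dot Z$ on $I\cap\Lambda_\nu$. If $\ve$ is small, then for all $\nu$,
\[
|\dot Z|_{\sigma_{\nu+1}}\le C\ve^{-5}2^{q\nu}\eta_\nu\le\eta_\nu^{3/4}.
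\]
We have $|I|\le C\ve^2\eta_{\nu+1}$. So Taylor's formula and \eqref{start} give, for $\ell\in I\cap\Lambda_\nu$,
\[
\|\E_\ell(Z^*_\ell+U_{\nu+1}(\ell))\|_{\sigma_{\nu+1}}\le C\ve^{-10}4^{q\nu}\eta_\nu^2+C\ve^{-1}|I|\le\eta_{\nu+1}.
\]
This completes the induction. For every $\ell$ in the Borel set $\Lambda_\infty=\bigcap_\nu\Lambda_\nu$, the sequence $Z_\ell^*+U_\nu(\ell)$ converges to a limit $Z$ with
\begin{equation}\label{limit}
\E_\ell(Z)=0,\qquad |Z-Z^*_\ell|_1\le2\ve^{18}.
\end{equation}

\subsection{The set of amplitudes}

\begin{lma}\label{measure}
We have $|\Lambda\setminus\Lambda_\infty|=o(\ve^2)$ as $\ve\to0$.
\end{lma}

\begin{proof}
Condition \eqref{D1} removes a set of measure at most
\[
C\sum_{n\ge1}(1+n\ve^2)\ve^3n^{-3}\le C\ve^3.
\]
By \eqref{lower}, the $j$-th condition in \eqref{good} can fail only on
\[
\Sigma_j=\{\ell\in\Lambda:|\cos j\ell|\le2/j\}.
\]
This set consists of at most $C(1+j\ve^2)$ intervals. For $j$ larger than a fixed constant, $|d_j'|\ge j^2/2$ on each of them.

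\emph{The step $\nu=0$.} By Lemmas \ref{nonres} and \ref{matrix}, any fixed $j$ removes nothing once $\ve$ is small. So only indices $j\ge j_0(\ve)$ matter, where $j_0(\ve)\to\infty$ as $\ve\to0$. If $j\le\ve^{-4}$, the removed points satisfy $|d_j|\le C\vartheta_j$. If $j>\ve^{-4}$, then Lemma \ref{matrix} and \eqref{start} show that $\tilde d_j(\ell,Z_\ell^*)-d_j(\ell)$ has Lipschitz constant $C(j+\ve^{-1})\le j^2/4$. In both cases, the points removed from one interval of $\Sigma_j$ form a set of diameter at most $C\vartheta_j/j^2$. Hence
\[
|\Lambda_{-1}\setminus\Lambda_0|\le C\sum_{j\ge j_0(\ve)}(1+j\ve^2)\frac{\vartheta_j}{j^2}\le\frac{C\ve^2}{j_0(\ve)}+C\ve^4|\log\ve|.
\]

\emph{The steps $\nu\ge1$.} Put $j_\nu=\ve^{-4}\eta_\nu^{-1}$. For $j\le j_\nu$ we have $\vartheta_j\ge\frac12\ve^2\eta_{\nu-1}^{3/8}$. By Lemma \ref{matrix} and \eqref{ind}, passing from $U_{\nu-1}$ to $U_\nu$ changes $\tilde d_j$ by at most $C\eta_{\nu-1}^{3/4}\le2^{-\nu}\vartheta_j$. So these indices remove nothing.

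For $j>j_\nu$, the partition $\mathcal P_\nu$ cuts $\Sigma_j$ into at most $C(1+j\ve^2)+2\eta_\nu^{-1}\le Cj\ve^2$ intervals. On each of them $U_\nu$ is constant where it is defined. As before, the removed points in each interval form a set of diameter at most $C\vartheta_j/j^2$. Hence
\[
|\Lambda_{\nu-1}\setminus\Lambda_\nu|\le C\ve^2\sum_{j>j_\nu}\frac{\vartheta_j}j\le C\ve^4\eta_\nu^{1/4}.
\]
Summing over $\nu$ proves the lemma.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Carry out the construction for $\ve=2^{-n}$ and all large $n$. Let $\mathcal A$ be the union of the sets $\{a\in[\ve,2\ve):\ell(a)\in\Lambda_\infty\}$. On $[\ve,2\ve]$ the derivative $|\ell'(a)|$ is comparable to $\ve$. So Lemma \ref{measure} shows that $\mathcal A$ has density one at zero.

For $a\in\mathcal A$, \eqref{limit} and Lemma \ref{back} give an analytic $2\pi$-periodic solution $\Phi$ of \eqref{pot}. By Lemma \ref{series}, $R_0=k+O(a^2)$ and
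\[
\Phi=a\,y(r)\sin t+O(a^2)
\]
on a fixed complex neighborhood of $[-k,k]\times\R$. Since $\Phi$ is even in $r$, the function $\Phi(|\mathbf x|,t)$ is analytic on the closed ball, including the center. The density is $1-a\,y(r)\cos t+O(a^2)$. Its mean over the ball is constant in time, and equals $1+O(a^2)$ because $\int_0^kr^2y\,dr=-k^2y'(k)=0$.

Now apply \eqref{scale} with $\lambda_2=R_0$, and with $\lambda_1$ equal to $\bar\rho$ divided by this mean. We obtain an analytic periodic solution in the unit ball, with mean density $\bar\rho$, frequency $\omega=\lambda_2\lambda_3=k\bar h+O(a^2)$, and expansion \eqref{asym}. The first harmonic of $\rho(0,\cdot)$ is nonzero, so the period $2\pi/\omega$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
By Lemma \ref{back}, $\omega t_n=T(\ell,\tau+2n\ell)$ for some $\tau$, where $\ell=\ell(a)$. As $T-\tau$ is bounded, $\omega t_n=2n\ell+O(1)$. The function $\ell(a)$ is strictly decreasing for small $a>0$, by \eqref{curve} and Lemma \ref{sign}. The ratio $\ell/\pi$ is irrational by \eqref{D1}. Since $\ell$ is unchanged by time translation, it distinguishes the solutions. This proves (i).

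The Riemann variables satisfy $w_t+c_2w_r=-2uh/r$ and $z_t+c_1z_r=2uh/r$. Hence $\alpha=-w_t/c_2$ and $\beta=-z_t/c_1$. By \eqref{asym},
\begin{align*}
\alpha&=-a\omega\big(y(kr)\sin\omega t+y'(kr)\cos\omega t\big)+O(a^2),\\
\beta&=-a\omega\big(y(kr)\sin\omega t-y'(kr)\cos\omega t\big)+O(a^2).
\end{align*}
The function $y^2+(y')^2$ has a positive minimum on $[0,k]$, and a sinusoid stays below minus half its amplitude for one third of its period. This proves (ii).
\end{proof}

\end{document}
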